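\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\EE}{\mathcal E}
\newcommand{\Ext}{\operatorname{Ext}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Additive satellite operators and topological concordance to the Hopf link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Jim Davis, a winding number one satellite operator whose two-component link has Alexander polynomial one is the identity on topological knot concordance. In this paper we prove a partial converse. If a winding number $\pm1$ operator is merely a homomorphism, smoothly or topologically, then the two-variable Alexander polynomial of its link satisfies a Fox--Milnor condition. This proves the topological form of Hedden's conjecture on satellite homomorphisms for all such operators whose polynomial stays irreducible when roots of the axis variable are adjoined. We show further that an operator failing the condition is not polynomial of any degree.
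\end{abstract}
\maketitle

\section{Introduction}

A two-component link with an unknotted component acts on knots by the satellite construction, and so on the knot concordance group. We ask how much of the link this action remembers when the linking number is $\pm1$. Freedman proved that knots with Alexander polynomial one are topologically slice~\cite{FQ}, and J.~Davis proved that two-component links with Alexander polynomial one are topologically concordant to the Hopf link~\cite{Davis}. Such a link therefore acts on topological concordance as the identity, or as reversal. Cha, Kim, Ruberman and Strle showed that Davis's theorem fails smoothly even for links with unknotted components~\cite{CKRS}, and C.~W.~Davis and Ray used satellite operators to distinguish further examples~\cite{DR}.

Hedden conjectured that the only homomorphisms of the concordance group induced by satellite operators are zero, the identity and reversal; see~\cite{Miller}. The obstructions in~\cite{Miller,LMP,JKM} use branched covers whose degree divides the winding number, so they do not apply when it is $\pm1$. In that case Floer homology gives smooth obstructions, for example for the Mazur pattern~\cite{Levine}. In the topological category, Manchester showed that Casson--Gordon invariants and metabelian $\rho$-invariants do not separate the Mazur pattern from the identity, and offered this as evidence that it acts as the identity~\cite{Manchester}. We give a topological obstruction to additivity that can be read from the Alexander polynomial of the link.

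To state it we need some terminology. A pattern $P$ is the first component of an oriented link $L=(L_1,L_2)$ with $L_2$ unknotted. Let $t$ and $s$ be the meridians of $L_1$ and $L_2$. We regard $\Delta_L(t,s)$ as an element of the principal ideal domain $\F[t^{\pm1}]$, where
\[
\F=\bigcup_{n\ge1}\Q(s^{1/n}).
\]
Write $\doteq$ for equality up to units, and put $\bar f(t,s)=f(t^{-1},s^{-1})$. A \emph{shear} of $f$ is a unit multiple of $f(ts^r,s)$ for some $r\in\Q$. A \emph{sheared norm} is a unit times a product $\prod f_ig_i$, in which each $g_i$ is a shear of $\bar f_i$. In particular, a polynomial with an odd number of irreducible factors is not a sheared norm.

\begin{thm}\label{T:main}
Let $P$ be a pattern with winding number $\pm1$ and link $L$. If $P$ induces a homomorphism of the smooth or the topological knot concordance group, then $\Delta_L$ is a sheared norm.
\end{thm}

Together with Davis's theorem this gives the following.

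\begin{cor}\label{C:converse}
Let $P$ have winding number $\pm1$. Suppose that $\Delta_L$ is either a unit of $\F[t^{\pm1}]$ or not a sheared norm; this holds, for instance, if it has at most one irreducible factor. Then the following are equivalent.
\begin{enumerate}
\item $P$ induces a homomorphism of the topological concordance group.
\item $\Delta_L=1$.
\item $L$ is topologically concordant to a Hopf link.
\item $P$ acts on topological concordance as the identity or as reversal.
\end{enumerate}
\end{cor}

This falls short of Hedden's full conjecture. We prove nothing about other winding numbers, or about patterns whose polynomial is a nontrivial sheared norm. In the smooth category the case $\Delta_L=1$ is also left open.

The variable $s$ is the longitude of the companion, so metabelian invariants cannot see it. In Section~\ref{S:tools} we construct a quotient of a slice disk group in which such longitudes are central, and analyze modules over it. The framework is that of Cochran, Orr and Teichner~\cite{COT}. Separating summands by coprime polynomials in this setting is an idea of Cochran, Harvey and Leidy~\cite{CHL}. We prove Theorem~\ref{T:main} in Section~\ref{S:proof}, where we also check that it applies to the Mazur pattern. In Section~\ref{S:higher} we show that the operators it excludes are not polynomial of any degree, and that an operator determines $\Delta_L$ up to sheared norms.

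\section{Composition factors and central longitudes}\label{S:tools}

Knots and links are oriented. We call a knot \emph{slice} if it bounds a locally flat disk in an integral homology $4$-ball, so our obstructions apply in both categories. We write $E(K)$ for the exterior of $K$, $-K$ for its reversed mirror image, and $U$ for the unknot. If $X$ is the exterior of $L$, then $E(P(K))=X\cup E(K)$. Here the longitude of $L_2$ is glued to the meridian of $K$, and $s$ is glued to the longitude of $K$. For winding number $\pm1$, the Torres conditions~\cite{Torres} say that, up to signs and monomials,
\begin{equation}\label{E:torres}
\bar\Delta_L=\Delta_L,\qquad \Delta_L(t,1)=\Delta_{P(U)}(t),\qquad \Delta_L(1,s)=1 .
\end{equation}

\subsection*{A Fox--Milnor condition}

Let $\Gamma$ be a poly-(torsion-free abelian) group with an epimorphism $\varphi\colon\Gamma\to\Z$. Let $H=\ker\varphi$, and choose $t\in\Gamma$ with $\varphi(t)=1$. The ring $\Q H$ is an Ore domain~\cite[Proposition 2.5]{COT}; let $\K$ be its division ring of fractions. The skew Laurent ring
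\[
R=\K[t^{\pm1};\alpha],\qquad \alpha(x)=txt^{-1},
\]
is a left and right principal ideal domain containing $\Q\Gamma$. It has an involution that inverts the elements of $\Gamma$.

Finitely generated torsion left $R$-modules have finite length, and their Grothendieck group is free abelian on the simple modules. Let $V^*$ be $\Ext^1_R(V,R)$, made into a left module by the involution. This is an exact duality on such modules, and $(R/Rg)^*\cong R/R\bar g$.

Suppose that $Y$ has the homotopy type of a finite complex, and is given a homomorphism $\pi_1Y\to\Gamma$ for which $H_*(Y;R)$ is torsion. Put
\[
\tau(Y)=\sum_i(-1)^i[H_i(Y;R)]
\]
in the Grothendieck group. By the Mayer--Vietoris sequence, $\tau$ satisfies inclusion--exclusion. A circle mapping to $g$, with $\varphi(g)\ne0$, has $\tau=[R/R(g-1)]$; this depends only on the conjugacy class of $g$. A torus on which $\varphi$ is nonzero has $\tau=0$, as one sees by cutting it into two annuli.

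The next lemma is a version of Milnor's duality argument~\cite{Milnor}; compare~\cite{CF}.

\begin{lemma}\label{L:FM}
Let $W$ be the exterior of a slice disk, with meridian $\mu$. Let $\pi_1W\to\Gamma$ be a homomorphism taking $\mu$ to $t$. Then $\tau(\partial W)=\tau(W)+\tau(W)^*$.
\end{lemma}

\begin{proof}
The pair $(W,\mu)$ is acyclic, so $H_*(W,\mu;R)$ is torsion by~\cite[Proposition 2.10]{COT}. Hence $H_*(W;R)$ is torsion. Poincar\'e duality and universal coefficients give $H_i(W,\partial W;R)\cong H_{3-i}(W;R)^*$. Thus $\tau(W,\partial W)=-\tau(W)^*$, and the exact sequence of the pair finishes the proof.
\end{proof}

\subsection*{A nilpotent coefficient system}

Keep $W$ as above. Fix distinct integers $n_1,\dots,n_m>1$, with product $N$. The module $H_1(W;\Q[t^{\pm1}])$ is finite dimensional over $\Q$. Let $B_i$ be its primary summand for the cyclotomic polynomial $\Phi_{n_i}$, and put $B=\bigoplus B_i$. Let $C$ be the $(t-1)$-primary summand of $\bigwedge^2_\Q B$, with equivariant projection $\pi\colon\bigwedge^2_\Q B\to C$. Let $C_0\subset C$ be the subspace fixed by $t$.

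Make $H=B\times C$ into a group by the rule
\[
(b,c)(b',c')=\bigl(b+b',\ c+c'+\tfrac12\pi(b\wedge b')\bigr).
\]
The commutator of these two elements is $(0,\pi(b\wedge b'))$. The action of $t$ defines a group $\Gamma=H\rtimes\Z$. It is poly-(torsion-free abelian), and $C_0$ is central in it.

\begin{lemma}\label{L:lift}
The natural homomorphism $\pi_1W\to B\rtimes\Z$ lifts to $\Gamma$.
\end{lemma}

\begin{proof}
The obstruction lies in $H^2(\pi_1W;C)$, which injects into $H^2(W;C)$. Since $t$ acts unipotently on $C$, this local system is an iterated extension of trivial systems $\Q$. As $H^2(W;\Q)=0$, we have $H^2(W;C)=0$.
\end{proof}

From now on $\Gamma$ is this group, and $t\in\Gamma$ denotes the image of the meridian. Conjugation by $t$ induces the original actions on $H/C=B$ and on $C$. In particular $\alpha^N$ acts unipotently on both.

\subsection*{Polynomials with central coefficients}

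Write the rational vector space $C_0$ multiplicatively, and let $k$ be the field of fractions of $\Q C_0$. It is central in $R$, so $k[t^{\pm1}]$ is a commutative subring of $R$. Elements of $C_0$ that are linearly independent are algebraically independent in $k$. Fix an algebraic closure $\bar k$, and put
\[
\EE=\{\zeta z:\ \zeta^N=1,\ z\in C_0\}\subset\bar k^\times .
\]

\begin{lemma}\label{L:simple}
Let $g,g'\in k[t^{\pm1}]$ be irreducible.
\begin{enumerate}
\item If $R/Rg$ and $R/Rg'$ share a composition factor, then $r'/r\in\EE$ for some roots $r$ of $g$ and $r'$ of $g'$.
\item If no two distinct roots of $g$ have ratio in $\EE$, then $R/Rg$ is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k'$ be a finite Galois extension of $k$ over which $gg'$ splits. We first show that $\K'=k'\otimes_k\K$ is a division ring, and find the possible eigenvalues of $\alpha$ on it.

Order $B$ and $C/C_0$ lexicographically, using bases in which $\alpha^N$ is unitriangular. Order their central extension $H/C_0$ by comparing first in $B$. This is a two-sided order preserved by $\alpha^N$. An element of $A=k'\otimes_{\Q C_0}\Q H$ is a finite sum of monomials $d\otimes h$, with the $h$ in distinct cosets of $C_0$. Taking the largest monomial is multiplicative, so $A$ is a domain. Its localization $\K'$ is a domain of finite dimension over $\K$, and is therefore a division ring. The largest monomial extends to a homomorphism from $\K'^\times$ to the group of monomials, and this homomorphism commutes with $\alpha^N$.

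Suppose that $\alpha(x)=cx$, with $x\in\K'^\times$ and $c\in k'$. Let $d\otimes h$ be the largest monomial of $x$. Then $d\otimes\alpha^N(h)=c^Nd\otimes h$, so $c^N\in C_0$. Since $C_0$ is divisible, $c\in\EE$.

Now put $R'=k'\otimes_kR=\K'[t^{\pm1};\alpha]$. For $r\in k'^\times$, the module $S_r=R'/R'(t-r)$ has dimension one over $\K'$, so it is simple. An isomorphism $S_{r'}\to S_r$ takes $1$ to an element $x\in\K'^\times$ with $\alpha(x)r=r'x$. Hence it forces $r'/r\in\EE$. The Chinese remainder theorem in $k'[t^{\pm1}]$ gives
\[
k'\otimes_k(R/Rg)=\bigoplus_{g(r)=0}S_r ,
\]
and likewise for $g'$. This proves (1).

Under the hypothesis of (2), these summands are pairwise non-isomorphic. So a submodule of $R/Rg$ becomes, over $k'$, the sum of a Galois-invariant set of them. The Galois group permutes them transitively, so the submodule is zero or everything.
\end{proof}

\subsection*{Concordance to the Hopf link}

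We include the following standard fact; compare~\cite{CDR}.

\begin{lemma}\label{L:hopf}
If $L$ is topologically concordant to the Hopf link with linking number $1$, then $P(K)$ is topologically concordant to $K$ for every $K$.
\end{lemma}

\begin{proof}
Let $A_1\cup A_2\subset S^3\times I$ be the concordance. Replace a tubular neighborhood of $A_2$ by $E(K)\times I$, using the satellite gluing. The result is a homology cobordism from $S^3$ to $S^3$, in which $A_1$ joins $P(K)$ to $K$. The group $\pi_1E(K)$ dies in either boundary sphere. It contains the meridian of $A_2$, which normally generates the group of the complement of $A_2$. So the cobordism is simply connected, and it is homeomorphic to $S^3\times I$ by~\cite{FQ}.
\end{proof}

\section{Examples and proof of Theorem~\ref{T:main}}\label{S:proof}

\subsection*{Alexander polynomial of the Mazur link}

The link of the Mazur pattern is the two-bridge link $b(14,5)$. Its group is $\langle a,b\mid aw=wa\rangle$, where
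\[
w=bab^{-1}a^{-1}b^{-1}abab^{-1}a^{-1}b^{-1}ab .
\]
Its Alexander polynomial is the Fox derivative $\partial w/\partial b$. With $a=t$ and $b=s^{-1}$, this is
\[
s(s-1)t^2-(s^2-s+1)t-(s-1).
\]
The discriminant is $s^2(u^2+2u-7)$, where $u=s+s^{-1}$. It has four simple nonzero roots, so it is not a square in any $\Q(s^{1/n})$. The polynomial is therefore irreducible over $\F$. By Theorem~\ref{T:main}, the Mazur pattern is not a homomorphism of topological concordance. The same argument applies whenever $\Delta_L$ is quadratic in $t$ and its discriminant has a nonzero root of odd multiplicity.

\subsection*{Satellites of torus knots}

Let $P_1,\dots,P_l$ be patterns with winding number $1$, not necessarily distinct. Let $X_j$ and $\Delta_j$ be the exteriors and Alexander polynomials of their links, and put $\Delta=\prod\Delta_j$. Call a root of unity $\zeta$ \emph{exceptional} if either of the following holds:
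\begin{itemize}
\item $\zeta$ is a root of $\Delta(t,1)$;
\item for some $a\in\Q$, the element $\zeta s^a\in\bar\F$ is a root of $\Delta$, or a ratio of two roots of $\Delta$.
\end{itemize}
There are only finitely many exceptional roots of unity. Choose distinct primes $p_1,q_1,\dots,p_m,q_m$ that divide none of their orders. Put $n_i=p_iq_i$ and $N=\prod n_i$. Then the only $N$th root of unity that can be exceptional is $1$.

Let $K_i$ be the $(p_i,q_i)$ torus knot. It is fibered, and its Alexander polynomial is $\Phi_{n_i}$. For a nonempty set $I\subset\{1,\dots,m\}$, let $K_I$ be the connected sum of the $K_i$ with $i\in I$. Choose nonempty sets $I_1,\dots,I_l$ and signs $\varepsilon_j$, and consider
\begin{equation}\label{E:J}
J=\varepsilon_1P_1(K_{I_1})\#\cdots\#\varepsilon_lP_l(K_{I_l}).
\end{equation}
We identify $E(-K)$ with $E(K)$ by a reflection. This preserves the meridian and inverts the longitude. Thus $X_1,\dots,X_l$ lie in $E(J)$, and we base each so that the meridian of $P_j$ is the meridian of $J$.

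For the next two propositions, suppose that $J$ is slice with disk exterior $W$. Give $W$ the coefficient system of Lemma~\ref{L:lift}.

\begin{proposition}\label{P:central}
The image of $\pi_1X_j$ in $\Gamma$ is abelian, and $s$ maps to an element $s_j\in C_0$. The elements $s_j$ are nontrivial. If $I_j\neq I_{j'}$, then $s_j$ and $s_{j'}$ are linearly independent.
\end{proposition}

\begin{proof}
Let $\Pi$ be the kernel of $\varphi$ on $\pi_1X_j$. Filling in the second component of the link gives an exact sequence of $\Q[t^{\pm1}]$-modules
\[
\Q s\longrightarrow H_1(\Pi;\Q)\longrightarrow H_1(E(P_j(U));\Q[t^{\pm1}])\longrightarrow0 .
\]
Here $t$ fixes $s$, because $s$ commutes with the longitude of the second component, on which $\varphi=1$. So $H_1(\Pi;\Q)$ is annihilated by $(t-1)\Delta_{P_j(U)}$, and its $(t-1)$-primary part is spanned by $s$.

By~\eqref{E:torres} and the choice of primes, this annihilator is coprime to each $\Phi_{n_i}$. Hence $\Pi$ maps trivially to $B$, and so it maps into $C$. The induced map $H_1(\Pi;\Q)\to C$ vanishes on every primary part except the one spanned by $s$. Its image therefore lies in the central subgroup $C_0$, and the first assertion follows.

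Consider now one copy of $E(K_i)$ in $E(J)$. The rational Blanchfield form of $J$ is the orthogonal sum of those of the $P_j(U)$ and of the torus knots that occur in~\eqref{E:J}, with the appropriate signs~\cite{LM}. The kernel of the map from the Alexander module of $J$ to $H_1(W;\Q[t^{\pm1}])$ is isotropic~\cite[Theorem 4.4]{COT}. The Alexander module of $K_i$ is simple and its form is nonsingular. It therefore injects, and its image lies in $B_i$.

The longitude of $K_i$ is $\prod[a_\nu,b_\nu]$, where $\{a_\nu,b_\nu\}$ is a symplectic basis of curves on the fiber. These curves form a basis of the rational Alexander module, so $\omega=\sum a_\nu\wedge b_\nu$ is nonzero in $\bigwedge^2B_i$. The monodromy is symplectic, so $t$ fixes $\omega$. Thus the longitude maps to the nontrivial element $\omega$ of $C_0\cap\bigwedge^2B_i$.

Finally, $s_j$ is the image of the longitude of $K_{I_j}$. So it lies in $\bigoplus_i\bigwedge^2B_i$, and its $i$th component is nonzero exactly when $i\in I_j$. This proves the remaining assertions.
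\end{proof}

The substitution $s\mapsto s_j$ embeds $\F$ in $k$, and $k$ is a union of purely transcendental extensions of the image. So irreducible polynomials over $\F$ remain irreducible over $k$. We will also use that an element of $C_0$ which is algebraic over the field generated by some of the $s_j$ lies in their rational span. Put
\[
D=\prod_j\Delta_j(t,s_j)\in k[t^{\pm1}].
\]

\begin{proposition}\label{P:parity}
Let $f\in\F[t^{\pm1}]$ be an irreducible factor of $\Delta_1$ such that $\bar f$ is a shear of $f$. Let $\Omega\subset\bar k$ be the set of $\EE$-multiples of the roots of $f(t,s_1)$. Then the number of irreducible factors of $D$ with a root in $\Omega$, counted with multiplicity, is even.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the set of simple $R$-modules that occur as composition factors of $R/Rg$, for some irreducible $g\in k[t^{\pm1}]$ with a root in $\Omega$. Since $\Omega$ is Galois invariant, all the roots of such a $g$ lie in $\Omega$. By Lemma~\ref{L:simple}(1), if an irreducible $g'$ has no root in $\Omega$, then $R/Rg'$ has no composition factor in $\mathcal S$.

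Let $\sigma$ be an automorphism of $\bar k$ extending the involution of $k$. The roots of $\bar g$ are the elements $\sigma(r)^{-1}$, where $r$ is a root of $g$. Because $\bar f$ is a shear of $f$, the map $r\mapsto\sigma(r)^{-1}$ preserves $\Omega$. Hence $\mathcal S$ is preserved by the duality $*$. By Lemma~\ref{L:FM}, the sum of the coefficients of the members of $\mathcal S$ in $\tau(\partial W)$ is even. We compute this sum by cutting up $\partial W$.

First, $\Omega$ is disjoint from $\EE$. Otherwise $f$ would have a root $\zeta s^a$ with $\zeta^N=1$, and the choice of primes would force $\zeta=1$. Then $\Delta_1(s^a,s)=0$, so $\Delta_1(1,1)=0$, contrary to~\eqref{E:torres}.

The manifold $\partial W$ is the zero surgery on $J$. It is the union of the $X_j$, the torus knot exteriors and the surgery solid torus. These pieces are glued along tori, and along annuli whose cores are meridians of $J$ or of the companions. By Proposition~\ref{P:central}, all these meridians map to conjugates of $t$. So the gluing tori contribute zero to $\tau(\partial W)$, while the annuli and the solid torus contribute multiples of $[R/R(t-1)]$.

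Each $E(K_i)$ is the union of two solid tori, with cores $u$ and $v$, along an annulus with core $h=u^{p_i}=v^{q_i}$. The curve $h$ is the product of the longitude and the $n_i$th power of the meridian. So it maps to a conjugate of $t^{n_i}z$, for some $z\in C_0$. The modules $R/R(u-1)$ and $R/R(v-1)$ are quotients of $R/R(h-1)$. All the roots of $t-1$ and of $t^{n_i}z-1$ lie in $\EE$. Thus none of the pieces considered so far contributes a member of $\mathcal S$.

It remains to consider $X_j$. Its coefficient system factors through $k[t^{\pm1}]$, over which $R$ is flat because it is torsion-free. The group $H_0(X_j;k[t^{\pm1}])$ vanishes since $s_j\ne1$. The group $H_2$ vanishes since $X_j$ has the homotopy type of a $2$-complex with Euler characteristic zero and $\Delta_j\neq0$. The order of $H_1$ is $\Delta_j(t,s_j)$. Consequently
\[
\sum_j\tau(X_j)=-\sum_g[R/Rg],
\]
where $g$ runs over the irreducible factors of $D$ with multiplicity.

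Each of these modules $R/Rg$ is simple. Indeed, suppose that $g$ divides $\Delta_j(t,s_j)$ and has two roots with ratio $\zeta z\in\EE$. Then $z=s_j^a$ for some $a\in\Q$, and $\zeta=1$ by the choice of primes. The irreducible polynomials $g(t)$ and $g(ts_j^a)$ share a root, so they have the same finite set of roots. This forces $a=0$, and Lemma~\ref{L:simple}(2) applies.

The sum of the coefficients of $\mathcal S$ in $\tau(\partial W)$ is therefore minus the number in the statement.
\end{proof}

\subsection*{Proof of Theorem~\ref{T:main}}

Sort the irreducible polynomials of $\F[t^{\pm1}]$ into classes under shearing. Call a class \emph{symmetric} if it is preserved by $f\mapsto\bar f$. Since $\bar\Delta_L\doteq\Delta_L$, conjugate classes occur equally often among the factors of $\Delta_L$. Hence $\Delta_L$ is a sheared norm exactly when every symmetric class occurs an even number of times.

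\begin{proposition}\label{P:odd}
In~\eqref{E:J}, suppose that all the $P_j$ equal $P$, that the sets $I_j$ are distinct, and that $l$ is odd. If $J$ is slice, then $\Delta_L$ is a sheared norm.
\end{proposition}

\begin{proof}
Let $f$ be an irreducible factor of $\Delta_L$ in a symmetric class, and let $e$ be the number of factors of $\Delta_L$ in that class. We carry out the count in Proposition~\ref{P:parity}. Let $g$ be an irreducible factor of $\Delta_L$, and suppose that $g(t,s_j)$ has a root
\[
r'=\zeta zr,\qquad \zeta^N=1,\quad z\in C_0,\quad f(r,s_1)=0 .
\]

If $j=1$, then $z=s_1^a$ for some $a\in\Q$, and $\zeta=1$ by the choice of primes. So $g$ is a shear of $f$. Conversely, if $g$ is a shear of $f$, the roots of $g(t,s_1)$ lie in $\Omega$. Thus $\Delta_L(t,s_1)$ contributes $e$ to the count.

If $j\ne1$, then $s_1$ and $s_j$ are algebraically independent by Proposition~\ref{P:central}. We have $z=s_1^as_j^b$ for some $a,b\in\Q$. The element
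\[
c=s_1^ar=\zeta^{-1}s_j^{-b}r'
\]
is algebraic over both $\Q(s_1)$ and $\Q(s_j)$, so it is an algebraic number. Thus $f$ has the root $cs^{-a}$ and $g$ has the root $\zeta cs^b$. Again $\zeta=1$ by the choice of primes. So $f$ and $g$ are both shears of the minimal polynomial of $c$ over $\Q$. Conversely, suppose that $f$ is a shear of a polynomial in $\Q[t]$. Then for every $g$ in the class of $f$, the roots of $g(t,s_j)$ lie in $\Omega$.

The total count is therefore $le$ if $f$ is a shear of a polynomial in $\Q[t]$, and $e$ otherwise. It is even and $l$ is odd, so $e$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Reversing $L_1$ composes the operator with reversal, which is an automorphism of the concordance group. It also replaces $t$ by $t^{-1}$, which preserves sheared norms. So we may assume that the winding number is $1$. If $P$ is a homomorphism in either category, then
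\[
P(K_1)\#P(K_2)\#-P(K_1\#K_2)
\]
is slice. Apply Proposition~\ref{P:odd} with $m=2$ and $l=3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:converse}]
Assume (1). By Theorem~\ref{T:main} and the hypothesis, $\Delta_L$ is a unit of $\F[t^{\pm1}]$. So it is a power of $t$ times a Laurent polynomial in $s$, and (2) follows from~\eqref{E:torres}. Davis's theorem~\cite{Davis} says that (2) implies (3). Lemma~\ref{L:hopf}, after reversing $L_1$ if necessary, shows that (3) implies (4). Clearly (4) implies (1).
\end{proof}

Shears enter because $t$ need not act semisimply on $B$. An element $s_j$ may then lie in the image of $t-1$ on $C$, in which case $t$ and $ts_j^a$ are conjugate in $\Gamma$. We do not know whether Theorem~\ref{T:main} holds with ordinary norms.

\section{Higher differences and distinct operators}\label{S:higher}

A map $P$ between abelian groups is \emph{polynomial of degree less than $m$} if its $m$th difference
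\[
\sum_{I\subset\{1,\dots,m\}}(-1)^{|I|}P\Bigl(\sum_{i\in I}x_i\Bigr)
\]
vanishes for all $x_1,\dots,x_m$. Homomorphisms have degree less than $2$. Using more torus knots strengthens Theorem~\ref{T:main} as follows.

\begin{theorem}\label{T:poly}
Let $P$ have winding number $\pm1$. Suppose that $P(U)$ is slice and that $\Delta_L$ is not a sheared norm. Then $P$ is not polynomial of any degree on the smooth or the topological concordance group. This remains true on the subgroup generated by torus knots.
\end{theorem}

\begin{proof}
As before, assume that the winding number is $1$. Evaluate the $m$th difference on $K_1,\dots,K_m$. The term with $I=\emptyset$ is slice. The remaining terms form a knot as in~\eqref{E:J}, with $l=2^m-1$ distinct index sets. By Proposition~\ref{P:odd}, this knot is not slice.
\end{proof}

The same count compares two operators. It shows that the action on knots determines the Alexander polynomial of the link up to sheared norms.

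\begin{theorem}\label{T:compare}
Let $P$ and $P'$ be patterns with winding number $1$ and links $L$ and $L'$. If $P(K)$ and $P'(K)$ are topologically concordant for every torus knot $K$, then $\Delta_L\Delta_{L'}$ is a sheared norm.
\end{theorem}

\begin{proof}
In~\eqref{E:J} take $m=1$ and $J=P(K_1)\#-P'(K_1)$, which is slice. In the exterior of either link, the longitude of the first component is homologous to $s$. By Proposition~\ref{P:central}, the longitude of $J$ therefore maps to $s_1s_2^{-1}$. This longitude is trivial in $\pi_1W$, so $s_1=s_2$ and $D=(\Delta_L\Delta_{L'})(t,s_1)$.

Let $f$ be an irreducible factor of $\Delta_L\Delta_{L'}$ in a symmetric class. Renumbering the two summands if necessary, we may apply Proposition~\ref{P:parity} to $f$. As in the case $j=1$ of the proof of Proposition~\ref{P:odd}, the factors that it counts are exactly the shears of $f$. So every symmetric class occurs an even number of times in $\Delta_L\Delta_{L'}$.
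\end{proof}

\end{document}
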